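\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\begin{document}

\begin{abstract}
We study the evolution of $H=-\Delta+V$ on $\R^2$ when $V$ is integrable and only its negative part satisfies a logarithmic condition. With no assumption at zero energy, we show that
$$\|e^{itH}P_{ac}-F_t\|_{L^1\to L^\infty}\le C|t|^{-1},$$
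where $F_t$ has finite rank, and both $C$ and the rank depend only on the size of $V$. For $V\ge0$ one can take $F_t=0$, and $C$ depends only on the scale invariant norm $\|V\|_1$. Neither decay condition can be relaxed. We also determine the potentials for which $F_t$ can be omitted.
\end{abstract}

\title[Uniform dispersive estimates in dimension two]{Uniform dispersive estimates for two-dimensional Schr\"odinger operators with integrable potentials and arbitrary behavior at zero energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $H=-\Delta+V$ on $\R^2$ with $V$ real, and let $P_{ac}$ be the projection onto its absolutely continuous subspace. Suppose for the moment that $|V(x)|\les\la x\ra^{-\beta}$. Schlag \cite{Sc} obtained the bound
\begin{equation}\label{disp}
\|e^{itH}P_{ac}\|_{L^1\to L^\infty}\les|t|^{-1}
\end{equation}
for $\beta>3$ when $H\psi=0$ has no nonzero bounded solution. Such a solution is an s-wave resonance if it has a nonzero limit at infinity, an eigenfunction if it is in $L^2$, and a p-wave resonance otherwise. The main theorem of Erdo\u gan and Green \cite{EG} extends \eqref{disp} to the case of an s-wave resonance alone, for $\beta>4$. In the remaining cases it gives \eqref{disp} for $\beta>6$ after subtracting an operator $F_t$ with $\|F_t\|_{L^1\to L^\infty}\les1$. Both papers rest on the threshold expansions of Jensen and Nenciu \cite{JN}.

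Decay in weighted spaces, including the rate $1/\log t$ for a p-wave resonance, goes back to Murata \cite{Mur}; see also Toprak \cite{Top}. A finite rank $F_t$ of size $1/\log t$ was found in dimension four in \cite{EGG4}. Following \cite{EGG2}, Yajima \cite{Yaj} showed that the planar wave operators are bounded on all $L^p$, $1<p<\infty$, exactly when there is no p-wave resonance. Cheng, Miao and Yao \cite{CMY} recently settled the endpoints. For $\beta>8$ their result yields \eqref{disp} at a zero eigenvalue, provided that there is an s-wave resonance, there is no p-wave resonance, and certain second moments vanish.

The norm of $V$ that respects the scaling of \eqref{disp} is $\|V\|_1$. In dimension three, Beceanu and Goldberg \cite{BG} treated a scaling-critical class. In the plane, Moulin \cite{Mou} proved high energy bounds when $\sup_x\int|V(y)||x-y|^{-1/2}dy<\infty$, and Beceanu \cite{Bec} studied the wave equation under almost critical conditions with zero regular. The constants in these results for large potentials depend on the individual operator.

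We prove a form of the theorem of \cite{EG} that is uniform in $V$ and asks only integrability of $V_+$. Here $V=V_+-V_-$, and $H$ is the form sum. For $M>0$ and $\Lambda\ge2$, let $\cV(M,\Lambda)$ consist of all real $V$ such that $\|V\|_1\le M$ and, for every $x$,
\begin{equation}\label{class}
\begin{gathered}
\int_{|x-y|<1/\Lambda}V_-(y)\log^-|x-y|\,dy\le\frac14,\\
\int_{|y|>\Lambda}V_-(y)\big(\log|y|+\log^-|x-y|\big)\,dy\le\frac14,
\end{gathered}
\end{equation}
where $\log^-r=\max(0,-\log r)$. We write $\la f,g\ra=\int fg$.

\begin{theorem}\label{main}
There are $N$ and $C$, depending only on $M$ and $\Lambda$, such that the following holds for all $V\in\cV(M,\Lambda)$. The positive spectrum of $H$ is purely absolutely continuous, and there are real $e_1,\dots,e_N\in L^\infty$ with
\begin{equation}\label{codim}
|\la e^{itH}P_{ac}f,g\ra|\le C|t|^{-1}\|f\|_1\|g\|_1
\end{equation}
whenever $\la f,e_k\ra=\la g,e_k\ra=0$ for all $k$. There are operators $F_t$ of rank at most $2N$ such that
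$$\|e^{itH}P_{ac}-F_t\|_{L^1\to L^\infty}\le C|t|^{-1},\qquad \sup_{|t|\ge1}\|F_t\|_{L^1\to L^\infty}\le C.$$
If $V\ge0$ and $\|V\|_1\le M$, then
$$\|e^{itH}\|_{L^1\to L^\infty}\le C(M)|t|^{-1}.$$
\end{theorem}

For a single potential one can say more.

\begin{theorem}\label{fixed}
Let $V\in\cV(M,\Lambda)$. Then $\|e^{itH}P_{ac}\|_{L^1\to L^\infty}\le C_V/\log|t|$ for $|t|\ge2$, and hence the same is true of $F_t$. Moreover, \eqref{disp} holds if and only if every bounded solution of $H\psi=0$ that tends to zero at infinity belongs to $L^2$.
\end{theorem}

\noindent{\bf Remarks.} i) Both theorems apply as soon as
\begin{equation}\label{hyp}
V_+\in L^1,\qquad \int V_-(x)\log\big(2+|x|+V_-(x)\big)\,dx<\infty .
\end{equation}
Indeed, with $L=2+|y|+V_-(y)$, either $\log^-|x-y|\le\log L$, or both $V_-(y)$ and $|y|$ are at most $|x-y|^{-1}$. This gives \eqref{class} for large $\Lambda$. In particular, for $\beta>2$ all potentials with $|V|\le A\la x\ra^{-\beta}$ lie in one class.\\
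ii) For $\beta>2$ a solution tending to zero satisfies $\psi(x)=\frac1{2\pi}\int\log\frac{|x-y|}{|x|}V\psi(y)\,dy$, and iteration gives $\psi=O(|x|^{-1})$. The condition in Theorem~\ref{fixed} then says that there is no p-wave resonance. Thus $\beta>2$ suffices in both parts of the theorem of \cite{EG}. Under \eqref{hyp} there are further obstructions, such as $\psi=(\log|x|)^{-\gamma}$ for large $|x|$, with $\gamma>0$.\\
iii) The proof uses compactness and gives no explicit values for $C$ and $N$.

\smallskip
One might hope to treat every $V\in L^1$. The next result shows that this is impossible, and that neither weight in \eqref{hyp} can be lowered.

\begin{prop}\label{sharp}
Let $\omega(r)$ be bounded and decrease to $0$ as $r\to\infty$. There are bounded potentials of each of the following kinds for which \eqref{codim}, with $P_{ac}$ read as $\mathbf 1_{(0,\infty)}(H)$, fails for every choice of $C,N,e_1,\dots,e_N$:
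\begin{enumerate}
\item[(a)] $V\ge0$ and $\int V\omega(|x|)\,dx<\infty$;
\item[(b)] $V\le0$, $V\in L^1$ and $\int|V|\,\omega(|x|)\log(2+|x|)\,dx<\infty$.
\end{enumerate}
\end{prop}

Threshold expansions are not uniform in $V$, and we do not use them. We work at one dyadic frequency $\lambda\approx1/R$ at a time. The resolvent turns out to be uniformly bounded in the region $|x|\gtrsim R$, and inside that radius it is bounded modulo one finite dimensional space that serves all $R$. Several ideas are borrowed. Carleman estimates based on truncated fundamental solutions are those of Sawyer \cite{Saw}. Their use against positive eigenvalues follows Ionescu--Jerison \cite{IJ} and Koch--Tataru \cite{KT}, and the proof of resolvent bounds by contradiction is classical, see \cite{Ag}. The expansion on short frequency intervals is modeled on the Wiener inversion argument of \cite{BG}.

Section~\ref{sec:local} collects elliptic estimates, and Section~\ref{sec:carl} treats unique continuation. The finite dimensional space is constructed in Section~\ref{sec:zero}, and the resolvent is bounded in Section~\ref{sec:res}. The three results above are proved in Sections~\ref{sec:disp}, \ref{sec:fixed} and~\ref{sec:sharp}.

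\section{Local estimates}\label{sec:local}

Through Section~\ref{sec:disp}, $V\in\cV(M,\Lambda)$ and implicit constants depend only on $M,\Lambda$. Let $B_r=B(0,r)$, $\cA_r=\{r\le|x|\le2r\}$ and $|u|_r=\|u\|_{L^\infty(\cA_r)}$. The mean of $|u|$ over $B(x,r)$ is $\Av_ru(x)$. Fix a smooth radial $0\le\chi\le1$, equal to $1$ on $B_{5/4}$ and supported in $B_{7/4}$, and put $\chi_r=\chi(\cdot/r)$.

A solution always means a locally bounded distributional solution. By mollification, a locally bounded $u$ with $\Delta u\in L^1_{loc}$ is in $H^1_{loc}$, and it may be tested against bounded, compactly supported $H^1$ functions. Let $\cD_R$ be the space of bounded $v$ that vanish outside $B_R$ and satisfy $Hv\in L^2$. It lies in the domain of $H$, and in that of the Dirichlet realization of $H$ on $B_R$.

\begin{defin}
An open set $U$ is admissible for $q$ if $\|G_U(\Re q)_-\|_\infty\le\frac14$, where $G_U$ is the Dirichlet Green operator of $-\Delta$ on $U$.
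\end{defin}

For a disc of radius $1/(2\Lambda)$ we have $G_U(x,y)\le\frac1{2\pi}\log^-|x-y|$. For $U=\{|x|>\Lambda\}$, comparison with the exterior of the unit disc gives
$$G_U(x,y)\le\tfrac1{2\pi}\log\big(|y|+|y|^2/|x-y|\big)\le\tfrac3{2\pi}\big(\log|y|+\log^-|x-y|\big).$$
In both cases $\|G_UV_-\|_\infty\le\frac18$. Throughout, $\zeta$ denotes a complex function with
$$|\zeta(x)|\le10^{-3}R^{-2}.$$
Then any subset of one of these two kinds of sets that fits in a disc of radius $20R$ is admissible for $V-\zeta$. If $V\ge0$, every disc of radius $20R$ is admissible.

\begin{lemma}\label{local}
Let $(-\Delta+q)u=f$ with $q\in L^1_{loc}$. If $B(x,r)$ is admissible, then with an absolute constant
\begin{equation}\label{mean}
\|u\|_{L^\infty(B(x,r/2))}\le C\big(\Av_ru(x)+r\|f\|_{L^2(B(x,r))}\big).
\end{equation}
If $U=\{r<|x|<2r'\}$ is admissible and $r\le r'$, then
\begin{equation}\label{max}
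\|u\|_{L^\infty(U)}\les|u|_r+|u|_{r'}+r'\|f\|_2 .
\end{equation}
If $\|q\|_{L^1(\cA_r)}\les1$, then
\begin{equation}\label{cac}
r\|[\Delta,\chi_r]u\|_2\les|u|_r+r\|f\|_{L^2(\cA_r)}.
\end{equation}
If $q$ is real and bounded, the Dirichlet Green function $g$ of $-\Delta+q$ on an admissible disc of radius at most $1$ is nonnegative, and $\int g(x,y)|q(y)|dy+\|g(x,\cdot)\|_2\les1$.
\end{lemma}

\begin{proof}
By Kato's inequality, $|u|-G_U((\Re q)_-|u|+|f|)$ is subharmonic in $U$. Also $\|G_U\|_{2\to\infty}\les\operatorname{diam}U$. The maximum principle gives \eqref{max}. At a point $y$ at distance $d$ from $\partial B(x,r)$ we get
$$|u(y)|\le\Av_{d/4}u(y)+\tfrac14\sup\nolimits_{B(y,d/4)}|u|+Cd\|f\|_{L^2(B(x,r))}.$$
Multiplying by $d^2$ and taking the supremum yields \eqref{mean}. To get \eqref{cac}, test the equation against $\bar u$ times the square of a cutoff. Finally, the Green operator $g_+$ of $-\Delta+q_+$ satisfies $0\le g_+\le G_U$ and $g_+q_+\le1$, and $g=\sum_n(g_+q_-)^ng_+$, where the ratio has norm at most $\frac14$ on $L^\infty$.
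\end{proof}

\begin{lemma}\label{coer}
There is a family $\ell=(\ell_1,\dots,\ell_{N_0})$ of averages over squares in $B_{4\Lambda}$, depending only on $\Lambda$, such that
\begin{equation}\label{ell}
\|v\|_\infty\les R\|(H-\zeta)v\|_2+|\ell(v)|,\qquad v\in\cD_R,\ R\ge\Lambda.
\end{equation}
The spectral subspace of $H$ for $(-\infty,0]$, and that of its Dirichlet realization on $B_r$ for $(-\infty,3r^{-2})$, have dimension at most $N_0$.
\end{lemma}

\begin{proof}
By Schur's test, $\int V_-|v|^2\le\frac18\|\nabla v\|_2^2$ if $v$ is supported in $\{|x|>\Lambda\}$ or in a disc of radius $1/(2\Lambda)$. A quadratic partition of unity extends this to all $v\in H^1$, with an error $C\int_{B_{2\Lambda}}|v|^2$. Poincar\'e's inequality on small squares covering $B_{3\Lambda}$ then gives
$$\int V_-|v|^2+\int_{B_{3\Lambda}}|v|^2\le\tfrac14\|\nabla v\|_2^2+C|\ell(v)|^2 .$$
Since $-\Delta\ge5r^{-2}$ on $B_r$, the dimension bounds follow. It also follows that $\|\nabla v\|_2+\|v\|_{L^2(B_{3\Lambda})}$ is controlled by the right side of \eqref{ell}. Now use \eqref{mean} in $B_{2\Lambda}$ and \eqref{max} outside.
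\end{proof}

\section{Carleman estimates and a doubling inequality}\label{sec:carl}

Let $H_k=J_k+iY_k$, so that the outgoing free resolvent $\cR_0(\lambda^2)$ has kernel $\frac i4H_0(\lambda|x-y|)$. Write $x=re^{i\theta}$, $y=\rho e^{i\phi}$, and define for $n\ge1$
\begin{align*}
E_n(x,y)&=\frac i4\Big(H_0(|x-y|)-\sum_{|k|<n}H_{|k|}(r)J_{|k|}(\rho)e^{ik(\theta-\phi)}\Big),\\
E_n^0(x,y)&=-\frac1{2\pi}\Big(\log|1-y/x|+\Re\sum_{0<k<n}\frac{(y/x)^k}k\Big),\\
W_n(r)&=\exp\Big(-\int_r^\infty(n^2-s^2)_+^{1/2}\,\frac{ds}s\Big),\qquad W_0=1.
\end{align*}

\begin{lemma}\label{kernel}
Let $0<d\le\frac14$ and $d_n(x)=dr/(n+r)$. Uniformly in $n$,
\begin{align}
\Av_{d_n(x)}[E_n(\cdot,y)](x)&\le C_d\,W_n(\rho)/W_n(r),&& r\ge1,\label{K1}\\
\Av_{r/(4n)}[E^0_n(\cdot,y)](x)&\le C(\rho/r)^p,&&\max(n-1,\tfrac14)\le p\le n.\label{K2}
\end{align}
\end{lemma}

\begin{proof}
The weights vary by a bounded factor on these discs. By Plancherel, the mean of $|\sum c_ke^{ik\theta}|$ over an arc of length $\approx1/L$ is at most a multiple of
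\begin{equation}\label{arc}
\sum_{|k|\le L}|c_k|+\Big(L\sum_{|k|>L}|c_k|^2\Big)^{1/2}.
\end{equation}
So it suffices to bound \eqref{arc} for the Fourier coefficients in $\theta-\phi$, which are even in $k$. Let $r_<=\min(r,\rho)$ and $r_>=\max(r,\rho)$.

For $2\pi E_n^0$ the coefficients are $(r_</r_>)^k/(2k)$ if $k\ge n$, and $-\mathbf 1_{\rho>r}k^{-1}\sinh(k\log(\rho/r))$ if $0\le k<n$ (a limit for $k=0$). As $k^{-1}\sinh(ks)$ increases with $k$, all of them are $O((n+k)^{-1}(\rho/r)^p)$. Taking $L=n$ gives \eqref{K2}.

For $-4iE_n$, Graf's addition formula gives $c_k=H_k(r_>)J_k(r_<)$ if $k\ge n$, and $c_k=\mathbf 1_{\rho>r}\Phi_k$ if $k<n$, where $\Phi_k=H_k(\rho)J_k(r)-H_k(r)J_k(\rho)$. The uniform Airy approximations \cite[Ch.~11, \S10]{Ol} imply
$$|J_k(s)|\le Ca_k(s)W_k(s),\quad |H_k(s)|\le C\frac{a_k(s)}{W_k(s)},\quad a_k(s)=\la k+s\ra^{-\frac14}\la k-s\ra^{-\frac14},$$
for $s>0$ and $s\ge\frac12$ respectively. The ratio $W_k(r_<)/W_k(r_>)\le1$ decreases with $k$. Hence in all cases
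$$|c_k|\le Ca_k(r)a_k(\rho)W_n(\rho)/W_n(r).$$
Take $L=4(n+r)$. The second term of \eqref{arc} is acceptable, because $a_k(r)^2\les1/k$ for $k>L$ and the sum of $a_k(\rho)^2$ over a dyadic range of $k$ is $O(1)$. If $r_>\ge n/2$, then $r_>\gtrsim L$, and the first term is handled by H\"older's inequality with
$$\sum_{k\le L}a_k(r_<)^{3/2}\les L^{1/4},\qquad\sum_ka_k(r_>)^3\les L^{-1/2}.$$
Let $r_><n/2$. Then $a_k(r)a_k(\rho)\les1/n$ for $k\ge n$. As a function of $\log\rho$, $\Phi_k$ solves $\Phi''=(k^2-\rho^2)\Phi$, vanishes at $\rho=r$, and has a derivative there that is independent of $k$. For $k<n$ we have $|k^2-\rho^2|\le n^2-\rho^2$, so $|c_k|\le\mathbf 1_{\rho>r}|\Phi_n|\les n^{-1}W_n(\rho)/W_n(r)$. This proves \eqref{K1}.
\end{proof}

Call $q$ \emph{small} if $\|q\|_1\le\eps_0$ and all discs $B(x,|x|/4)$ are admissible for $q$. Here $\eps_0$ is a sufficiently small absolute constant. The restriction of $V-\zeta$ to an annulus in $\{2\Lambda\le|x|\le2R\}$, or of $V$ to one in $\{|x|\ge2\Lambda\}$, is small if its $L^1$ norm is at most $\eps_0$.

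\begin{corollary}\label{weight}
Let $q$ be small and $(-\Delta+q)v=g$ in $\R^2\setminus\{0\}$. Then
$$\|mv\|_\infty\le C\sum_{r\in2^{\mathbb Z}}r\|mg\|_{L^2(\cA_r)},$$
with an absolute constant, in each of the following cases:
\begin{enumerate}
\item[(i)] $v$ vanishes near $0$ and $\infty$, and $m=\min(c_1|x|^{p_1},c_2|x|^{p_2})$, where $c_1,c_2>0$ and $p_1,p_2\ge\frac14$ lie in a common interval $[n-1,n]$;
\item[(ii)] $m=|x|^p$ with $\frac14\le|p|\le\frac34$, and $mv$ is bounded.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $v=E_n^0(g-qv)$. In case (i) this holds because $\Delta v$ annihilates harmonic polynomials. In case (ii) with $p>0$ and $n=1$, the difference is harmonic in $\R^2\setminus\{0\}$ and is $O(|x|^{-p})$, so it vanishes. By \eqref{K2}, $m(x)\Av_{|x|/(4n)}v(x)\le C\|mg\|_1+C\eps_0\|mv\|_\infty$. Apply \eqref{mean} and absorb the last term. For $p<0$ use $E_1^0(y,x)=E_1^0(1/x,1/y)$.
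\end{proof}

The next lemma is a form of Rellich's theorem and unique continuation that survives weak limits of potentials.

\begin{lemma}\label{rellich}
Let $\lambda_j\to\lambda>0$ and $u_j=\cR_0(\lambda_j^2)\nu_j$. Assume that $\|\nu_j\|_1$ and $\|u_j\|_\infty$ are bounded and that $\widehat\nu_j(\lambda_j\cdot)\to0$ in $L^2(S^1)$. Let $D$ be a closed disc or empty, let $d>0$, let $\|q_j\|_1$ be bounded, and let $\|f_j\|_2\to0$. Assume that on each compact subset of $\R^2\setminus D$, for large $j$,
$$(-\Delta+q_j-\lambda_j^2)u_j=f_j$$
and discs of radius at most $d$ are admissible for $q_j-\lambda_j^2$. Then $u_j\to0$ locally uniformly in $\R^2\setminus D$.
\end{lemma}

\begin{proof}
We may take $\lambda=1$ and pass to a subsequence with $\nu_j\to\nu$ and $|q_j|\to\mu$ in $C_0(\R^2)^*$. The free kernel vanishes at infinity and is locally in $W^{1,1}$. Hence $u_j\to u=\cR_0(1)\nu$ in $L^1_{loc}$. By \eqref{mean} it suffices to show that $u=0$ off $D$.

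The measure $\nu$ annihilates all translates of the functions $J_{|k|}(\rho)e^{ik\phi}$. So $u=E_n\nu$ for every $n$ and every choice of origin. By \eqref{mean},
\begin{equation}\label{dom}
|\nu|(dx)\le C\Av_{d_n(x)}u(x)\,\mu(dx)\quad\text{where }x\ne0,\ \operatorname{dist}(x,D)>d,
\end{equation}
and $d$ may be decreased at will. Since $u$ is bounded, $\nu$ has no atoms, and we may delete the atoms of $\mu$. Then only countably many circles have positive $\mu$-measure. Choose an origin that is not the center of any of them, and let $r_0\ge1$ be minimal with $D\subset\overline{B_{r_0}}$.

Suppose that $b=\sup\{|x|:x\in\operatorname{supp}u\}\in(r_0,\infty]$. Fix $d<\min(b-r_0,\frac14)$. For $r_0+d<a<b$ put $X_n=\sup_{|x|\ge a}W_n(|x|)\Av_{d_n(x)}u(x)$, which is finite. As $\operatorname{supp}\nu\subset\operatorname{supp}u$, \eqref{K1} and \eqref{dom} give
$$X_n\le C_dW_n(a)\|\nu\|+C_dX_n\,\mu(\{a\le|x|\le b\}).$$
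For $a$ close to $b$ the last term can be absorbed, for all $n$ at once. When $|x|>a$ we have $W_n(a)/W_n(|x|)\to0$ and $d_n(x)\to0$ as $n\to\infty$. So $u=0$ a.e.\ in $|x|>a$, a contradiction. Thus $\operatorname{supp}u\subset\overline{B_{r_0}}$ for a dense set of origins, and these discs intersect in $D$.
\end{proof}

From now on $R$ is dyadic, and $R_*$ is the least dyadic number with $R_*\ge32\Lambda$.

\begin{lemma}\label{doubling}
There is $n_0\les1$ such that if $R\ge R_*$ and $(H-\zeta)u=f$ in $B_{2R}$, then
$$|u(x)|\les(R/\la x\ra)^{n_0}\big(|u|_R+R\|f\|_2\big),\qquad|x|\le R.$$
\end{lemma}

\begin{proof}
For dyadic $r\in[R_*/2,R]$ let $m(r)=|u|_r+r\|f\|_2$, except that for $r=R_*/2$ the supremum is taken over all of $B_{R_*}$. It suffices to prove $m(r)\les m(2r)$.

\emph{One step.} Suppose that $m(r/2)\le Lm(r)$, or that $r=R_*/2$. We claim that $m(r)\le L'm(2r)$ with $L'=L'(L,M,\Lambda)$. If not, rescaling gives a sequence of examples with $r=1$, $m(1)=1$ and $m(2)\to0$. By \eqref{cac}, Lemma~\ref{rellich} applies to the compactly supported functions $\chi_2(1-\chi_{1/2})u$, with $\lambda_j=1$, $q=(V-\zeta+1)\mathbf 1_{B_4}$ and $D=\overline{B_{7/8}}$. For $r=R_*/2$ use $\chi_2u$ and $D=\emptyset$. The lemma gives $m(1)\to0$, a contradiction.

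\emph{Long runs.} Divide the annuli $\cA_r$ into $O(1)$ consecutive runs, each of which is a single annulus or has $\int|V-\zeta|\le\eps_0$. We treat the runs in increasing order. Consider one of the second type, starting at $\rho$. The first part covers any bounded number of steps, and in particular $m(\rho)\le Lm(4\rho)$ with $L\les1$. Apply Corollary~\ref{weight} to $(1-\chi_\rho)\chi_{r'}u$, with $r'$ in the run. For $2\rho\le r\le r'/2$ and $p\ge1$ we obtain
$$r^pm(r)\le C_0\big((2\rho)^pm(\rho)+(2r')^pm(r')\big),$$
where $C_0$ does not depend on $p$. Fix $p$ with $2^p\ge2C_0L$. The choice $r=4\rho$ gives $\rho^pm(\rho)\les(r')^pm(r')$ for $r'\ge8\rho$. The inequality with exponent $p+1$ and $r'=2r$ then gives
$$m(r)\les(\rho/r)m(r)+m(2r).$$
This suffices once $r/\rho$ exceeds a constant. The last step of the run is again covered by the first part.
\end{proof}

\section{Spectral structure near zero energy}\label{sec:zero}

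We begin with a substitute for the s-wave solutions $\alpha+\beta\log|x|$. Write $[r:r']=\max(r/r',r'/r)$. For a small real $q$, let $\cS$ be the space of solutions of $(-\Delta+q)\tau=0$ in $\R^2\setminus\{0\}$ that are $O(|x|^{1/4}+|x|^{-1/4})$. On $\cS$ we have the Wronskian
$$\cW(\sigma,\tau)=\la(-\Delta+q)(\chi_r\sigma),\tau\ra=\int\nabla\chi_r\cdot(\sigma\nabla\tau-\tau\nabla\sigma),$$
which does not depend on $r$.

\begin{lemma}\label{slow}
We have $\dim\cS\le2$ and $|\tau|_{r'}\les[r:r']^{1/4}|\tau|_r$ on $\cS$. For $\sigma,\tau\in\cS$ with $\tau\ne0$, and $r>0$, there is a scalar $\kappa$ with
\begin{equation}\label{par}
|\sigma-\kappa\tau|_r\les|\cW(\sigma,\tau)|/|\tau|_r.
\end{equation}
If $g$ is supported in $B_{2r}$ and $\|g\|_2\le1/r$, there are $\sigma=\sigma(g)\in\cS$ and $u$ such that $(-\Delta+q)(\chi_r\sigma+u)=g$ in $\R^2\setminus\{0\}$ and
$$|\sigma|_r\les1,\qquad|u(x)|\les[|x|:r]^{-3/4},\qquad\cW(\sigma,\tau)=\la g,\tau\ra\ \text{ for all }\tau\in\cS.$$
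\end{lemma}

\begin{proof}
The bound on $|\tau|_{r'}$ is Corollary~\ref{weight}(ii) for $\chi_r\tau$ and $(1-\chi_r)\tau$, with $p=\pm\frac14$. Now rescale to $r=1$. The function
$$\tau(x)+\int_{|y|<1}E_1^0(x,y)q\tau(y)\,dy+\int_{|y|>1}E_1^0(y,x)q\tau(y)\,dy$$
is harmonic in $\R^2\setminus\{0\}$ and is $O(|x|^{1/4}+|x|^{-1/4})$. So it equals $\alpha_\tau+\beta_\tau\log|x|$. Both integrals are $O(\eps_0|\tau|_1)$ in $W^{1,1}(\{\frac12<|x|<4\})$. With \eqref{mean} this gives $|\tau|_1\approx|\alpha_\tau|+|\beta_\tau|$, whence $\dim\cS\le2$. It also gives
$$\cW(\sigma,\tau)=2\pi(\beta_\sigma\alpha_\tau-\alpha_\sigma\beta_\tau)+O(\eps_0|\sigma|_1|\tau|_1).$$
Choose $\kappa$ so that the vectors $(\alpha,\beta)$ of $\sigma-\kappa\tau$ and $\tau$ are orthogonal in $\mathbb C^2$. Since $\cW(\sigma-\kappa\tau,\tau)=\cW(\sigma,\tau)$, \eqref{par} follows.

There is a solution $v^+$ of $(-\Delta+q)v=g$ with $|v^+|\les|x|^{-p}$ for all $p\in[\frac14,\frac34]$. If $q$ is bounded with compact support in $\R^2\setminus\{0\}$, this follows from Corollary~\ref{weight} and the Fredholm alternative for $v=E_1^0(g-qv)$. The general case follows by truncating $q$ and taking a limit in $L^1_{loc}$. Likewise there is a solution $v^-$ with $|v^-|\les|x|^p$. Take $\sigma=v^+-v^-$ and $u=(1-\chi)v^++\chi v^-$. The decay of $u$ at $0$ and $\infty$ and \eqref{cac} give $\la(-\Delta+q)u,\tau\ra=0$, which is the last assertion.
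\end{proof}

Divide $\{|x|\ge4\Lambda\}$ into $O(1)$ annuli $\{\rho\le|x|<\rho'\}$ with $\int|V|\le\eps_0$ on each. We call them \emph{stretches}; the last has $\rho'=\infty$. When working in a stretch, $q$ is the restriction of $V$ to it, and $\eta=1-\chi_\rho$. Put
$$\cK_R=\{v\in\cD_R:\|v\|_2\le R,\ \|Hv\|_2\le1/R\}.$$
The symmetry of $H$ gives the almost orthogonality relation
\begin{equation}\label{orth}
|\la Hv,v'\ra|\le[R:R']^{-1},\qquad v\in\cK_R,\ v'\in\cK_{R'}.
\end{equation}

\begin{lemma}\label{comb}
There is $L_0\les1$ with the following property. Let $v_j\in\cK_{R_j}$, where $L_0\rho\le R_1\le\dots\le R_n\le\rho'$ and $n\les1$. Put $\sigma_j=\sigma(\eta Hv_j)$, $w=\sum\theta_jv_j$ and $w^s=\sum\theta_j\chi_{R_j}\sigma_j$. Then
\begin{equation}\label{c1}
|w-w^s|(x)\les|w|_\rho(\rho/|x|)^{3/4}+\sum|\theta_j|\,[|x|:R_j]^{-3/4},\qquad|x|\ge2\rho.
\end{equation}
If $\ell(w)=0$, then
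\begin{gather}
\|w\|_{L^\infty(B_r)}\les|w^s|_r+\sum|\theta_j|(r/R_j)^{3/4},\qquad L_0\rho\le r\le R_1,\label{c2}\\
\|w\|_\infty\les\max|\theta_j|+\max|w^s|_{R_j}.\label{c3}
\end{gather}
\end{lemma}

\begin{proof}
We have $(-\Delta+q)(\eta w)=\sum\theta_j\eta Hv_j+[\Delta,\chi_\rho]w$. Solve for each term by Lemma~\ref{slow}, using \eqref{cac} for the last one. By Corollary~\ref{weight}(ii) the solutions add up to $\eta w$, and \eqref{c1} follows. If $\ell(w)=0$, then \eqref{ell} for $\chi_rw$ gives $\|w\|_{L^\infty(B_r)}\les|w|_r+\sum|\theta_j|r/R_j$. Insert \eqref{c1} and absorb $|w|_\rho$, taking $L_0$ large. This proves \eqref{c2}. Between consecutive radii $w^s$ is a single element of $\cS$. So \eqref{c3} follows from \eqref{max}, \eqref{c1}, and \eqref{c2} with $r=R_1$.
\end{proof}

We say that $R$ \emph{belongs} to a stretch if $L_0\rho\le R\le\rho'$. All but $O(1)$ dyadic $R\ge R_*$ belong to some stretch. Let $I=[\frac1{400},\frac1{100}]$.

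\begin{defin}
A radius $R\ge R_*$ is resonant if there are $\lambda\in I$ and a real $v\in\cD_R$ with $\|v\|_2=R$ and $R\|(H-\lambda^2R^{-2})v\|_2\le\delta_0$.
\end{defin}

\begin{lemma}\label{count}
For a suitable $\delta_0=\delta_0(M,\Lambda)>0$ there are $O(1)$ resonant radii.
\end{lemma}

\begin{proof}
It suffices to exclude $N_0+1$ resonant radii $R_j$ that belong to one stretch and have mutual ratios at least $L$, for a large $L\les1$. The corresponding $v_j$ lie in $\cK_{R_j}$. Choose a nontrivial combination $w=\sum\theta_jv_j$ with $\ell(w)=0$. Let $i$ maximize $|\theta_i|R_i^{1/2}$, and normalize $\theta_i=1$. By \eqref{orth},
$$\la Hv_i,w\ra=\lambda_i^2+O(\delta_0+L^{-1/2}).$$
By Lemma~\ref{slow}, \eqref{c1}, and \eqref{c2} with $r=L_0\rho$, we have $|w(x)|\les(R_i/|x|)^{1/2}$ everywhere. By Lemma~\ref{doubling}, $|v_i|\les s^{-n_0}\delta_0$ for $|x|\ge sR_i$. Splitting the integral at $|x|=sR_i$, we find
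$$|\la Hv_i,w\ra|\les\delta_0+R_i^{-2}\int|v_iw|\les s^{1/2}+s^{-n_0}\delta_0 .$$
This is a contradiction if first $s$, and then $\delta_0$ and $1/L$, are small.
\end{proof}

For the other radii $R\ge R_*$ we have, by definition,
\begin{equation}\label{nonres}
\|v\|_2\le\delta_0^{-1}R^2\|(H-\lambda^2R^{-2})v\|_2,\qquad v\in\cD_R,\ \lambda\in I.
\end{equation}
We can now construct the functions $e_k$. What matters is that their number does not grow with the number of scales.

\begin{prop}\label{finite}
Let $V$ be bounded, and fix any finite set of dyadic radii $R\ge R_*$. There are $N\les1$ points $x_k$ and real functions $e_k$ with $|e_k|\le2$ such that the measures $a_x=\delta_x-\sum_ke_k(x)\delta_{x_k}$ satisfy
\begin{equation}\label{ax}
|a_x(v)|\les R\|(H-\lambda^2R^{-2})v\|_2
\end{equation}
for all these $R$ and all $x\in\R^2$, $\lambda\in I$, $v\in\cD_R$.
\end{prop}

\begin{proof}
Let $\cK$ be the set of real $v$ for which the right side of \eqref{ax} is at most $1$ for some such $R,\lambda$ with $v\in\cD_R$. Its elements are continuous, and $\cK$ is bounded in $L^\infty$ by Lemma~\ref{doubling}. We claim that for some $n\les1$,
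\begin{equation}\label{claim}
\text{any $v_1,\dots,v_n\in\cK$ admit $\theta_j$ with }\max|\theta_j|=1,\quad\Big\|\sum\theta_jv_j\Big\|_\infty\les1.
\end{equation}
Given this, we use the familiar maximal determinant construction. Let $\Delta_m$ be the supremum of $|\det(v_i(x_k))_{i,k\le m}|$ over $v_i\in\cK$ and $x_k\in\R^2$, with $\Delta_0=1$. A row operation and \eqref{claim} give $\Delta_n\les\Delta_{n-1}$. Let $N\le n-1$ be maximal with $\Delta_N>0$, and choose $v_i,x_k$ with determinant of modulus at least $\Delta_N/2$. Let $e_k\in\operatorname{span}\{v_i\}$ satisfy $e_k(x_l)=\delta_{kl}$. By Cramer's rule, $|e_k|\le2$ and $|a_x(v)|\le2\Delta_{N+1}/\Delta_N\les1$ on $\cK$, as required.

\emph{Step 1: a single radius.} Suppose that $2N_0+1$ of the $v_j$ have the same $R$. Let $P$ be the spectral projection of the Dirichlet operator on $B_R$ for $(-\infty,3R^{-2})$. Then $\|(1-P)v_j\|_2\les R$, so $\|(1-P)Hv_j\|_2\les1/R$. A combination $w$ with $Pw=0$ and $\ell(w)=0$ is bounded by \eqref{ell}. By Lemma~\ref{count} and the pigeonhole principle, we may therefore assume that all radii are nonresonant and belong to one stretch. By \eqref{nonres}, after division by a constant we have $v_j\in\cK_{R_j}$.

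\emph{Step 2: grouping.} Order the $v_j$ by radius and form $(2N_0+3)^2$ consecutive groups of $N_0+5$ elements. The width of a group is the ratio of its extreme radii. By the Erd\H os--Szekeres theorem, there are $2N_0+3$ groups with monotone widths. Keep the $N_0+1$ of these in even position. If the widths increase, call the first element of each kept group its leader, and otherwise the last. The other elements are its followers. The discarded groups ensure the following: if $j$ follows $i$ and $s=[R_j:R_i]$, then neither $\rho$ nor the radius of any leader lies in $(R_j/s,sR_j)$.

\emph{Step 3: the followers of one leader have nearly parallel $\sigma_j$.} Take a combination $w$ of the leaders with $\max|\theta_k|=1$ and $\ell(w)=0$. Let the leader $i$ maximize $A=|w^s|_{R_i}$. By \eqref{c3} we may assume that $A$ is large, and then $\|w\|_\infty\les A$. Let $\tau=\sum\theta_k\sigma_k$, summed over the leaders that come after the followers of $i$. Then $|\tau|_{R_i}=A+O(1)$.

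Let $j$ follow $i$, and let $s=[R_j:R_i]$. For $2R_j/s\le|x|\le R_j$ we have $w^s=\tau$, so \eqref{c1} gives $|w-\eta\tau|\les A(R_j/(s|x|))^{3/4}$. For $|x|\le2R_j/s$, Lemma~\ref{slow} gives $|w|+|\tau|\les A(sR_j/|x|)^{1/4}$. Hence $\|w-\eta\tau\|_{L^2(B_{R_j})}\les AR_js^{-1/2}$. As $|\la Hv_j,w\ra|\les1/s$ by \eqref{orth}, we obtain
$$|\cW(\sigma_j,\tau)|=|\la Hv_j,\eta\tau\ra|\les As^{-1/2},\qquad\text{while}\qquad|\tau|_{R_j}\gtrsim As^{-1/4}.$$
By \eqref{par}, $\sigma_j=\kappa_j\tau+\sigma_j'$ with $|\sigma_j'|_{R_j}\les s^{-1/4}$. Consequently
\begin{equation}\label{foll}
|\kappa_j||\tau|_{R_j}\les1,\qquad|\sigma_j'|_r\les1\ \text{ for $r$ between $R_i$ and $R_j$}.
\end{equation}

\emph{Step 4: conclusion.} Take a new combination $w=\sum\theta_jv_j$ of the $N_0+4$ followers of $i$, with $\max|\theta_j|=1$ and
$$\ell(w)=0,\qquad\sum\theta_j\sigma_j'=0,\qquad\sum\theta_j\kappa_j=0.$$
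Then $w^s=\sum\theta_j\chi_{R_j}\sigma_j'+\tau\sum\theta_j\kappa_j\chi_{R_j}$, and in either sum all $\chi_{R_j}$ may be replaced by $\chi_{R_j}-1$. Fix a follower $m$. By \eqref{foll} the first sum is $O(1)$ on $\cA_{R_m}$: use $\chi_{R_j}$ if the leader comes first, and $\chi_{R_j}-1$ otherwise. By \eqref{max}, $|\tau|_{R_m}\les|\tau|_{R_j}$ holds either for all followers $j\ge m$ or for all $j\le m$. Using $\chi_{R_j}$ or $\chi_{R_j}-1$ accordingly, the second sum is $O(1)$ on $\cA_{R_m}$ as well. Now \eqref{c3} gives \eqref{claim}.
\end{proof}

\section{Resolvent estimates}\label{sec:res}

In this section $V$ is also bounded and compactly supported. Fix $R$ and rescale so that $R=1$, replacing $V$ by $R^2V(R\,\cdot)$. We speak of the \emph{low energy case} if originally $R\ge R_*$, and of the \emph{high energy case} otherwise. For the last assertion of Theorem~\ref{main}, where $V\ge0$, every $R$ is treated as high energy. Put $\mathcal E_s=\{|x|\ge s\}$ at low energy and $\mathcal E_s=\R^2$ at high energy. In all cases there is $d\approx1$, $d\le\frac18$, such that discs of radius at most $d$ in $\mathcal E_{1/16}$ are admissible.

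Let $B=B_3$, $\lambda_0\in I$ and $J=\{\lambda\in I:|\lambda-\lambda_0|\le\delta\}$. The small number $\delta$ is chosen later, and constants in this section do not depend on it. We let the energy $z=\lambda^2$, $\lambda\in J$, vary only inside $B$:
$$L=-\Delta-z\mathbf 1_B-\lambda_0^2\mathbf 1_{\R^2\setminus B}.$$
Let $G$ and $K$ be the outgoing inverses of $L$ and $L+V$. They are resolvents at energy $\lambda_0^2$ for real, bounded, compactly supported potentials. So they exist \cite{Ag} and have symmetric kernels, and $\partial_zK=K\mathbf 1_BK$.

\begin{lemma}\label{lap}
For compactly supported $f\in L^2$,
$$\|Kf\|_{L^\infty(\mathcal E_{1/8})}\les\big(\Im\la Kf,\bar f\ra\big)^{1/2}+\|f\|_{L^1\cap L^2}.$$
In particular, the first term on the right can be dropped if $\operatorname{supp}f\subset\mathcal E_{1/8}$.
\end{lemma}

\begin{proof}
Let $u=Kf$ and $\nu=(-\Delta-\lambda_0^2)u$. Then $\Im\la u,\bar f\ra=\Im\la u,\bar\nu\ra=c\|\widehat\nu(\lambda_0\cdot)\|^2_{L^2(S^1)}$. If the bound fails, there is a sequence of examples with left side $1$, right side tending to $0$, and $\lambda_0$ convergent. Choose $x_j\in\mathcal E_{1/8}$ with $|u_j(x_j)|\ge\frac12$. At high energy, translate $x_j$ to the origin. Lemma~\ref{rellich} with $D=\emptyset$ gives a contradiction.

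At low energy, Lemma~\ref{doubling} gives $|u_j|\les1$ for $|x|\ge\frac1{32}$. Replace $u_j$ by $(1-\chi_{1/32})u_j$. This does not change $\widehat\nu_j$ on the circle, and by \eqref{cac} the new $\nu_j$ are bounded in $L^1$. If $x_j$ has a bounded subsequence, apply Lemma~\ref{rellich} with $D=\overline{B_{1/16}}$. Otherwise translate as before.
\end{proof}

\begin{lemma}\label{kfun}
There is a function $k(\lambda)\ge1$ with $\int_Jk^2\,d\lambda\les1$ such that
\begin{equation}\label{kb}
\|Kf\|_{L^\infty(\mathcal E_{1/8})}\les k(\lambda)\|f\|_2,\qquad f\in L^2(B).
\end{equation}
Except at resonant low energy radii, one can take $k=1$, and $\|\mathbf 1_BK\mathbf 1_B\|_{2\to2}\les1$.
\end{lemma}

\begin{proof}
At high energy this follows from Lemma~\ref{lap}. At a nonresonant radius let $u=Kf$. Then \eqref{nonres} for $\chi_{1/4}u$ and Lemma~\ref{lap} give
$$\|u\|_{L^2(B)}\les\|f\|_2+\|u\|_{L^\infty(\mathcal E_{1/8})}\les\|f\|_2+\|f\|_2^{1/2}\|u\|_{L^2(B)}^{1/2},$$
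and both claims follow.

At a resonant radius, let $\phi_i$ be real orthonormal Dirichlet eigenfunctions of $H$ on $B$ for the eigenvalues below $\frac13$. There are at most $N_0$ of them. Put $k^2=1+\sum\Im\la K\phi_i,\phi_i\ra$. Then \eqref{kb} holds for $f=\phi_i$ by Lemma~\ref{lap}. If $f$ is orthogonal to all $\phi_i$, the Dirichlet solution of $(H-z)u=f$ satisfies $\|u\|_2\les\|f\|_2$, and
$$Kf=\chi u+K\big((1-\chi)f+[\Delta,\chi]u\big).$$
So \eqref{kb} follows from Lemmas~\ref{local} and~\ref{lap}.

Finally, $\mathbf 1_BK\mathbf 1_B=(1-(z-\lambda_0^2)A_0)^{-1}A_0$, where its value $A_0$ at $\lambda_0$ is compact and $\Im A_0\ge0$. Hence $h(z)=\la K\phi_i,\phi_i\ra$ extends analytically to $\Im z>0$, and there $\Im h\ge\Im z\,\|K\phi_i\|^2_{L^2(B)}\ge\Im z\,|h|^2$. The Poisson representation gives $\int_J\Im h(\lambda^2)\,d\lambda\les\Im h(i)\le1$.
\end{proof}

For functions of $\lambda\in J$ we use the submultiplicative norm
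$$\|b\|_*=\begin{cases}\sup|b|+\delta\sup(|b'|/k^2)&\text{at resonant low energy radii},\\ \sup|b|+\delta\sup|b'|+\frac12\delta^2\sup|b''|&\text{otherwise}.\end{cases}$$
For a real measure $a$, put $\Gamma_R(a)=1$ at high energy, and at low energy put
$$\Gamma_R(a)=1+\sup_{|y|\ge1}\big\|a\big(\chi_{1/4}K(\cdot,y)\big)\big\|_*.$$

\begin{corollary}\label{Kker}
For $x,y\in\mathcal E_{1/4}$ we have $\|K(x,y)\|_*\les1+g_x(y)$, where $g_x\ge0$ is supported in $B(x,d)$ and $\int g_x(1+|V|)\les1$. If $|a(v)|\le A\|(H-\lambda^2)v\|_2$ for all $v\in\cD_1$ and $\lambda\in I$, then $\Gamma_R(a)\les1+A$.
\end{corollary}

\begin{proof}
Let $g_x$ be the Dirichlet Green function of $H-\lambda_0^2$ on $B(x,d)$ with pole $x$, and let $\tilde\chi=\chi_{d/4}(\cdot-x)$. At $\lambda=\lambda_0$ we have $K(\cdot,x)=\tilde\chi g_x+K[\Delta,\tilde\chi]g_x$. Lemmas~\ref{local} and~\ref{lap} give $|K(x,y)|\les1+g_x(y)$ there. By \eqref{kb} and symmetry, $\|K(\cdot,y)\|_{L^2(B)}\les k$. Thus $|\partial_zK(x,y)|\les k^2$, which is integrable over $J$. When the norm involves $\partial_z^2K=2K\mathbf 1_BK\mathbf 1_BK$, this kernel is $O(1)$ by Lemma~\ref{kfun}.

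For the last claim, the hypothesis and \eqref{cac} give
$$|a(\chi_{1/4}u)|\les A\big(|u|_{1/4}+\|(H-z)u\|_{L^2(B_{1/2})}\big).$$
Apply this to $K(\cdot,y)$ and its $z$-derivatives.
\end{proof}

\section{The uniform dispersive estimate}\label{sec:disp}

Fix a smooth $\varphi\ge0$ supported in the interior of $I$ with $\sum_{R\in2^{\mathbb Z}}\varphi(R\lambda)=1$ for $\lambda>0$. Let $U_R(t)=e^{itH}\varphi(R\sqrt H)\mathbf 1_{(0,\infty)}(H)$. Below, $\Gamma_R$ includes a supremum over $\lambda_0\in I$.

\begin{prop}\label{block}
Let $V$ be bounded and compactly supported, and let $a,a'$ be real measures of mass $O(1)$. For each $t\ne0$ there are $c_R\ge0$ with $\sum_Rc_R\les1$ and
$$\Big|\iint U_R(t)(x,y)\,a(dx)\,a'(dy)\Big|\les\Gamma_R(a)\Gamma_R(a')\min\big(R^{-2},c_R|t|^{-1}\big).$$
\end{prop}

\begin{proof}
Let $t>0$, rescale as above, and put $T=t/R^2$. With $\cR_V$ the outgoing resolvent of $H$ at $\lambda^2$, Stone's formula and the resolvent identity give
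\begin{equation}\label{stone}
U_R(t)=\frac{R^{-2}}{2\pi}\int e^{iT\lambda^2}\lambda\varphi(\lambda)\,(1-\cR_VV)\,\mathcal J\,(1-V\overline{\cR_V})\,d\lambda
\end{equation}
as kernels in the rescaled variables, where $\mathcal J(x,y)=J_0(\lambda|x-y|)$. A partition of unity restricts the integral to an interval $J$.

\emph{Step 1: expansion.} Put $D=\cR_0(\lambda^2)-G$, $\Omega=1-KV=(1+GV)^{-1}$ and $\cT=V\Omega$. We will use the series
\begin{equation}\label{series}
(1-\cR_VV)\mathcal J(1-V\overline{\cR_V})=\sum_{n,n'\ge0}\Omega(-D\cT)^n\mathcal J(-\overline{\cT}\,\overline D)^{n'}\overline\Omega^{\,t}.
\end{equation}
Let $\mathcal H$ be the space of bounded continuous $h$ with $(\Delta+z)h=0$ in $B$. The kernels $D,\overline D,\mathcal J$ belong to $\mathcal H$ in each variable. Steps 2 and 3 show that $D\cT$ has norm $O(\delta^{1/2})$ on $\mathcal H$. So for $h\in\mathcal H$ the series $u=\Omega\sum(-D\cT)^nh$ converges. It solves $u+\cR_0Vu=h$, which justifies \eqref{series}.

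\emph{Step 2: the free kernels.} Let $r=|x-y|$. Each of $D,\overline D,\mathcal J$ is a sum of $O(1)$ terms
\begin{equation}\label{legs}
e^{i\lambda s}b(\lambda;x,y),\qquad s\in\{0,\pm r\},\qquad\|b\|_*\les\la s\ra^{-1/2},
\end{equation}
and for $D,\overline D$ we also have $\|b\|_*\les\delta^{1/2}$. For $\mathcal J$ this is the usual Bessel asymptotics. The Neumann series for $G$ gives $\|(G-\cR_0(\lambda_0^2))(x,y)\|_*\les\delta$. It remains to consider $\cR_0(\lambda^2)-\cR_0(\lambda_0^2)$. If $r\le1/\delta$, take $s=0$ and use $|\partial_\lambda^m\cR_0|\les\la r\ra^{m-1/2}$ for $m=1,2$. If $r>1/\delta$, treat the two terms separately, with $s=r$ and $s=0$. Both amplitudes have norm $O(r^{-1/2})$.

\emph{Step 3: removal of the interior.} Fix a smooth radial probability density $\phi$ supported in $B_1$, and let $c(\lambda)=\int\phi(y)J_0(\lambda|y|)dy\approx1$. For $h\in\mathcal H$ the mean value property gives $h=h*\phi/c(\lambda)$ in $B_2$. Hence $L(\chi h)=Zh$, where $Zh=-[\Delta,\chi](h*\phi)/c(\lambda)$. The kernel of $Z$ is bounded and supported in $\cA_1\times B$. Put $S=Z-(1-\chi)V$, so that $Sh$ is supported in $|x|\ge1$. We have $\Omega(\chi h)=KL(\chi h)$, and $V\Omega h=-L\Omega h$ in $B$. Therefore
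\begin{equation}\label{ext}
\Omega h=(1-\chi)h+KSh,\qquad\la\cT h,h'\ra=-\la\Omega h,Sh'\ra,\qquad h,h'\in\mathcal H.
\end{equation}
Also $a(\Omega h)=a((1-\chi_{1/4})\Omega h)+a(\chi_{1/4}KSh)$. These formulas involve only the quantities bounded in Corollary~\ref{Kker} and by $\Gamma_R(a)$.

Let $\mu=|V|\,dx+\delta_{\{0\}}+|a|+|a'|$, where $\delta_{\{0\}}$ is the unit mass at the origin. We conclude that on $\mathcal H$
$$a(\Omega h)=\int h(y)\,b(\lambda;y)\,m_a(dy),\qquad\la\cT h,h'\ra=\iint h(x)h'(y)\,b(\lambda;x,y)\,m_\cT(dx,dy),$$
with amplitudes $\|b\|_*\le1$ and positive measures independent of $\lambda$, which satisfy
\begin{equation}\label{marg}
\int\xi\,dm_a\les\Gamma_R(a)\int\xi\,d\mu,\qquad\iint\big(\xi(x)+\xi(y)\big)\,dm_\cT\les\int\xi\,d\mu .
\end{equation}
Here $\xi$ is any positive function with $\xi(x)\approx\xi(y)$ for $|x-y|\le1$. We used that $\int g_x(1+|V|)\xi\les\xi(x)$ for such $\xi$.

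\emph{Step 4: the oscillatory integral.} There are $m$ terms in \eqref{series} with $n+n'+1=m$. Each is a sum of $C^m$ expressions $e^{i\lambda s}b(\lambda)$, $s=s_1+\dots+s_m$, integrated against $m_a\otimes m_\cT^{\otimes(m-1)}\otimes m_{a'}$. Their total size is at most $\Gamma_R(a)\Gamma_R(a')C^m\delta^{(m-1)/2}$, with $C$ independent of $\delta$. For small $\delta$ this proves the bound with $R^{-2}$. In particular we may take $c_R=t/R^2$ when $T<1$.

Let $T\ge1$ and $c=\frac1{400}$. Put $\gamma_R=1$ at resonant low energy radii, and $\gamma_R=1/T$ otherwise. For $|s|<cT$ the derivative of $T\lambda^2+s\lambda$ is at least $cT$, and we integrate by parts once or twice. For $|s|\ge cT$ we use van der Corput's lemma, noting that $\|b'\|_{L^1(J)}\le C_\delta\|b\|_*$. The $\lambda$-integral of $e^{i\lambda s}b$ in \eqref{stone} is thus at most
$$C_\delta\|b\|_*\big(\gamma_RT^{-1}+T^{-1/2}\mathbf 1_{|s|\ge cT}\big).$$
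If $|s|\ge cT$, then $|s_i|\ge cT/m$ for one of the factors \eqref{legs}. Its amplitude is then bounded by a multiple of
$$\la s_i\ra^{-1/2}\les mT^{-1/2}\vartheta(x_i-y_i),\qquad\vartheta(x)=[\la x\ra:T]^{-1/2}.$$
Apply \eqref{marg} to the two measures adjacent to this factor, with $\xi$ given by $\vartheta$, and to the others with $\xi=1$. The terms with a given $m$ contribute at most
$$C_\delta\,m^3C^m\delta^{(m-2)/2}\,\Gamma_R(a)\Gamma_R(a')\,\frac{c_R}{R^2T},\qquad c_R=\gamma_R+\iint\vartheta(x-y)\,d\mu\,d\mu .$$
We fix $\delta\approx1$ so small that the sum over $m$ converges.

\emph{Step 5: summation in $R$.} By Lemma~\ref{count}, $\sum_{R^2\le t}\gamma_R\les1$. In the original variables $\mu$ does not depend on $R$ and has mass $O(1)$, while $\vartheta(x)=[R(R^2+|x|^2)^{1/2}:t]^{-1/2}$. The first entry at least doubles when $R$ doubles. So $\sum_R\vartheta(x)\les1$ for every $x$, and $\sum c_R\les1$.
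\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose bounded, compactly supported truncations $V_n\in\cV(M,\Lambda)$ with $V_n\to V$ in $L^1$ and $H_n\to H$ in the strong resolvent sense. This is possible by monotone convergence of forms, applied to $V_+$ and then to $V_-$.

For fixed $R$, Lemma~\ref{doubling} and Corollary~\ref{Kker} bound $\Gamma_R(\delta_x)$ uniformly in $n$ and $x$. By Step 4, the spectral densities of $H_n$ have kernels that are uniformly bounded on compact subsets of $(0,\infty)$. Passing to the limit shows that the positive spectrum of $H$ is absolutely continuous. By Lemma~\ref{coer}, $P_{ac}=\mathbf 1_{(0,\infty)}(H)$.

Let $A_n(t)$ be the sum of the operators $U_R(t)$ for $H_n$ over a finite range of $R$. If the range grows slowly enough, $A_n(t)\to e^{itH}P_{ac}$ strongly for all $t$. By Proposition~\ref{block}, the radii $R<R_*$ contribute $O(1/|t|)$ to $\|A_n(t)\|_{1\to\infty}$. For $V\ge0$ this applies to all radii, and $P_{ac}=1$, so the last assertion follows. In general \eqref{mean} gives $\|v\|_\infty\les\|v\|_2+\|H_nv\|_2$. Hence $\|\mathbf 1_{[0,1]}(H_n)\|_{2\to\infty}\les1$, and the radii $R\ge R_*$ contribute $O(1)$. Thus
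\begin{equation}\label{crude}
\|A_n(t)\|_{1\to\infty}+\|e^{itH}P_{ac}\|_{1\to\infty}\les1+|t|^{-1}.
\end{equation}

Take $e_k^n,x_k^n,a_x$ from Proposition~\ref{finite} for $V_n$. Then $\Gamma_R(a_x)\les1$ by Corollary~\ref{Kker}. Since $f=\int f(x)a_x\,dx+\sum\la f,e_k^n\ra\delta_{x_k^n}$, Proposition~\ref{block} and \eqref{crude} give, for $\|f\|_1=\|g\|_1=1$,
$$|\la A_n(t)f,g\ra|\les|t|^{-1}+(1+|t|^{-1})\sum_k\big(|\la f,e_k^n\ra|+|\la g,e_k^n\ra|\big).$$
Along a subsequence $e_k^n\to e_k$ weak-$*$ in $L^\infty$, and \eqref{codim} follows. By Auerbach's lemma, there is a projection $Q$ of $L^1$ onto the annihilator of the $e_k$ with $\|Q\|\le N+2$. The operator $F_t=e^{itH}P_{ac}-Q^te^{itH}P_{ac}Q$ has the stated properties, by \eqref{codim} and \eqref{crude}.
\end{proof}

\section{Decay for a fixed potential}\label{sec:fixed}

Constants may now depend on $V$. We refer to the condition on solutions in Theorem~\ref{fixed} as (Z). For $R\ge R_*$, let $\alpha_R$ be the supremum of $|\ell(v)|$ over all $v\in\cD_R$ and $z\in\mathbb C$ such that
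\begin{gather*}
\min_{\lambda\in I}|R^2z-\lambda^2|\le\min(\delta_0/2,10^{-6}),\\
f=(H-z)v\ \text{ vanishes in }B_{R/4},\qquad R\|f\|_2\le1 .
\end{gather*}
It is finite by Lemma~\ref{doubling}.

\begin{lemma}\label{alpha}
We have $\alpha_R\les R/\log R$. If {\rm(Z)} holds, then $\alpha_R\les1$.
\end{lemma}

\begin{proof}
If either claim fails, there are $R_j\to\infty$ and $v_j,z_j,f_j$ as above with $|\ell(v_j)|=1$ and $\eps_j=R_j\|f_j\|_2\to0$. If the first fails, we can arrange $\eps_j=o(R_j^{-1}\log R_j)$. Large radii are nonresonant, so $v_j\in C\eps_j\cK_{R_j}$ by \eqref{nonres}. By \eqref{ell}, $\|v_j\|_\infty\les1$. A subsequence converges in $L^1_{loc}$, and by \eqref{mean} locally uniformly, to a bounded solution $\psi\neq0$ of $H\psi=0$. Since $\la Hv_j,\bar\psi\ra=0$,
\begin{equation}\label{pair}
|\la v_j,\bar\psi\ra|=|z_j|^{-1}|\la f_j,\bar\psi\ra|\les\eps_jR_j^2\sup_{|x|\ge R_j/4}|\psi|.
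\end{equation}
We work in the unbounded stretch.

\emph{Step 1: $\psi$ tends to zero.} Lemma~\ref{slow}, applied to the source $[\Delta,\chi_\rho]\psi$, gives $\psi=\eta\tau+O(\la x\ra^{-3/4})$ with $\tau\in\cS$. If $\tau$ does not tend to zero, then $|\tau|_r\approx1$ for $r\ge\rho$, by \eqref{max}. Let $\sigma_j=\sigma(\eta Hv_j)$. From $\la Hv_j,\psi\ra=0$ we get $|\cW(\sigma_j,\tau)|\les\eps_jR_j^{-3/4}$. By \eqref{par}, $\sigma_j=\kappa_j\tau+\sigma_j'$ with $|\kappa_j|\les\eps_j$ and $|\sigma_j'|_{R_j}\les\eps_jR_j^{-3/4}$. So $\sigma_j\to0$ locally, and \eqref{c1} yields $\psi=O(|x|^{-3/4})$, a contradiction.

\emph{Step 2: the case $\liminf_{r\to\infty}r|\psi|_r=0$.} Apply Corollary~\ref{weight} to $\eta\chi_r\psi$ with $m=\min(|x|^2,L|x|)$. Let $r\to\infty$ along a suitable sequence, and then let $L\to\infty$. This gives $|\psi|\les\la x\ra^{-2}$, so $\la v_j,\bar\psi\ra\to0$ by \eqref{pair}.

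The radial mean of $\psi$ is $\psi_0(x)=\frac1{2\pi}\int_{|y|>|x|}\log(|y|/|x|)V\psi(y)\,dy$. It is integrable because $|y|^2V\psi\in L^1$. A bounded, compactly supported $u$ with radial mean $u_0$ satisfies $\int|u-u_0||x|^{-2}dx\les\|\Delta u\|_1$, since the Green kernel of the cylinder $\R\times S^1$ is integrable once its zero mode is removed. Hence
$$|\la u,\bar\psi\ra|\les\int|u\psi_0|+\|\Delta u\|_1.$$
Take $u=v_j-\chi_r\psi$, for which $\Delta u=Vu-Hv_j-[\Delta,\chi_r]\psi$. The right side tends to zero as $j\to\infty$ and then $r\to\infty$. So $\|\psi\|_2=0$, a contradiction. Under (Z), Step 1 gives $\psi\in L^2$, and \eqref{mean} puts us in this case. The second claim is proved.

\emph{Step 3: the case $|\psi|_r\gtrsim1/r$ and $\eps_j=o(R_j^{-1}\log R_j)$.} We use Corollary~\ref{weight} with
$$m_j(x)=\min\big(|x|,(R_j|x|)^{1/2}/\log R_j\big).$$
The source $\eta Hv_j$ contributes $O(\eps_jR_j/\log R_j)=o(1)$. Applied to $\eta v_j$, the corollary gives $|\psi|\les1/|x|$ in the limit. Applied to $\eta(v_j-\chi_{R_j}\psi)$, it then gives $|v_j-\chi_{R_j}\psi|\le o(1)/m_j$ for $|x|\ge2\rho$. With \eqref{mean} we conclude that
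$$|\la v_j,\bar\psi\ra|\ge\int\chi_{R_j}|\psi|^2-o(\log R_j)\gtrsim\log R_j.$$
But \eqref{pair} bounds the left side by $C\eps_jR_j=o(\log R_j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fixed}]
Let $V_n$ be the truncations used above, and fix a nonresonant $R\ge R_*$. By Lemma~\ref{doubling}, the test functions defining resonance or $\alpha_R$ for $V_n$ are uniformly bounded, and hence precompact in $L^2$. Their limits are test functions for $V$. So for large $n$ the radius $R$ is nonresonant for $V_n$, and $\alpha_R(V_n)\le1+\alpha_R$.

By Lemma~\ref{kfun} and a Neumann series, the rescaled operator $K$ for $V_n$ extends analytically in $z$ to a complex neighborhood of fixed size. There $K(x,y)=O(1)$ for $x\in\cA_{1/4}$ and $|y|\ge1$. By \eqref{ell} and the definition of $\alpha_R$, $\|\chi_{1/4}K(\cdot,y)\|_\infty\les1+\alpha_R$. Cauchy's estimates give $\Gamma_R(\delta_x)\les1+\alpha_R$. The finitely many resonant radii have $\Gamma_R(\delta_x)\les1$ by Lemma~\ref{doubling} and Corollary~\ref{Kker}. Sum Proposition~\ref{block} over a finite range of $R$, let $n\to\infty$, and enlarge the range. Under (Z) this gives \eqref{disp}. In general it gives, for large $|t|$, the bound
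$$\frac1{|t|}\cdot\frac{|t|}{\log^2|t|}+\sum_{R^2>|t|}\frac1{\log^2R}\les\frac1{\log|t|}.$$

For the converse let $P=\mathbf 1_{(0,\infty)}(H)$. Suppose that a real $f\in L^1\cap L^2$ satisfies $|\la e^{itH}Pf,f\ra|\le C|t|^{-1}\|f\|_1^2$. By Phragm\'en--Lindel\"of in $\Re s>0$, we get $s\la e^{-sH}Pf,f\ra\le C\|f\|_1^2$ for $s>0$. Integration against $e^{-\kappa s}ds$ gives $\|(H+\kappa)^{-1}Pf\|_2^2\le C\kappa^{-1}\|f\|_1^2$. Optimizing in $\kappa$,
\begin{equation}\label{agmon}
|\la Pv,f\ra|\le2C^{1/2}\|v\|_2^{1/2}\|Hv\|_2^{1/2}\|f\|_1,\qquad v\in\operatorname{dom}H.
\end{equation}
Assume \eqref{disp}, and let $\psi$ be a bounded solution tending to zero. By \eqref{cac} and \eqref{agmon}, $\|P\chi_r\psi\|_\infty\les|\psi|_r^{1/2}\to0$. So $\psi$ is the uniform limit of $(1-P)\chi_r\psi$. These functions lie in a finite dimensional subspace of $L^2$, and therefore so does $\psi$.
\end{proof}

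\section{Sharpness of the decay assumptions}\label{sec:sharp}

\begin{proof}[Proof of Proposition~\ref{sharp}]
In both examples we place $k$ identical radial wells in the region $R_k<|x|<10k^2R_k$, for all large $k$, with $R_k$ increasing rapidly. Suppose that \eqref{codim} holds. It is scale invariant, so we may fix a large $k>N$ and measure lengths in units of $R_k$.

(a) The wells are $k\mathbf 1_{\cA_1}$, centered at points $4$ apart. Then $\int V\omega\les\sum k^2\omega(R_k)<\infty$. Let $\phi$ be the normalized ground state of $-\Delta+k\mathbf 1_{|x|>1}$, with eigenvalue $E\le6$. Then $\int_{|x|>1}\phi^2\le6/k$, and the energy inequality gives $\|[\Delta,\chi]\phi\|_2\les k^{-1/2}$. Some real combination $f$ of translates of $\chi\phi$ to $N+1$ wells annihilates the $e_i$ and has $\|f\|_2=1$. It satisfies $\|f\|_1^2\les N+1$ and $\|(H-E)f\|_2\les k^{-1/2}$. So $|\la e^{itH}f,f\ra|\ge\frac12$ at a time $t\approx k^{1/2}$. For large $k$ this contradicts \eqref{codim}.

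(b) Let $\eps=1/R_k$. Let $v_0=-Y_0(r)$ for $r\ge\eps$, continued as a $C^1$ function $\alpha-\beta r^2$ for $r<\eps$. Then $\alpha\approx\log R_k$ and $\beta\approx\eps^{-2}$. The wells are
$$(\Delta v_0+v_0)/v_0=(1-4\beta/v_0)\mathbf 1_{B_\eps}\le0,$$
centered at points $4k$ apart. In the original variables they have radius $1$ and depth $\approx1/\log R_k$. The two integrals in (b) are at most multiples of $\sum k/\log R_k$ and $\sum k\,\omega(R_k)$, which we can make finite. We also require $\log R_k\ge k$.

Let $f_i$ be the $L^1$-normalized indicators of $N+1$ wells. Choose a real $f=\sum\theta_if_i$ that annihilates all the functions $e_1,\dots,e_N$, with $\theta_1=1=\max|\theta_i|$ after relabeling. Let $v$ be $\chi_kv_0$ centered at the first well. Then
$$\la v,f\ra\approx\log R_k,\qquad\|v\|_2\les k^{1/2},\qquad\|(H-1)v\|_2\les k^{-1/2}.$$
Put $u=(1-P)v$, so that $\|(H-1)u\|_2\les k^{-1/2}$. The radial mean $u_0$ of $u$ about any of the wells satisfies, for $r\le\frac12$,
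$$\big|rv_0^2\,(u_0/v_0)'\big|=\frac1{2\pi}\Big|\int_{B_r}v_0\,(H-1)u\Big|\les k^{-1/2}\,r\,v_0(r).$$
Here $v_0\gtrsim1$, and $\|u\|_2\le\|(H-1)u\|_2$ by the spectral theorem. Hence $|u_0|\les k^{-1/2}v_0$ for $r\le\frac12$, and $|\la u,f\ra|\les(N+1)k^{-1/2}\log R_k$. For large $k$ we get $|\la Pv,f\ra|\gtrsim\log R_k\ge k$. But \eqref{agmon} bounds this quantity by $O(k^{1/2})$, a contradiction.
\end{proof}

\end{document}
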